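\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\cH{{\mathcal H}}
\def\cC{{\mathcal C}}
\def\cP{{\mathcal P}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\Mb{\overline{M}}
\def\e{\epsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Theta functions and Severi varieties]{Theta functions of Galois closures and the canonical class of Severi varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Projection from a point maps the Severi variety of plane curves of degree $d$ and genus $g$ to a Hurwitz space. We construct theta functions on the Galois closures of branched covers that do not vanish identically on the image of this map, and we compute their divisor classes. It follows that the normalized Severi variety and its quotient by $SL(3,\C)$ have big canonical classes whenever $(1+\e)d\le g\le c\,d^2$, where $c>0$ depends only on $\e$.
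\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Severi variety $V_{d,g}$ parametrizes irreducible nodal plane curves of degree $d$ and geometric genus $g$. It is irreducible by a theorem of Harris \cite{H}. Its birational geometry is classically accessible at the two ends of the range of $g$. For $g\le (3d-6)/2$ it dominates the moduli space $M_g$, whose Kodaira dimension was first computed in large genus by means of admissible covers \cite{HM}. For $g$ greater than roughly $d^2/3$ the nodes can be placed at general points, and $V_{d,g}$ is unirational \cite{AC}. In between, neither the curve nor its nodes are general. Diaz and Harris \cite{DH1} computed the canonical class of a partial compactification of $V_{d,g}$, and asked whether it is effective. Lozano Huerta and Ryan \cite{LR} treated this question for some numbers of nodes, using the Hilbert scheme of points in the plane.

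A plane curve also gives a branched cover of the line, by projection from a point. On the space of such covers, Kokotov, Korotkin and Zograf \cite{KKZ} found the divisor of an isomonodromic tau function and deduced a formula for the Hodge class. Their tau function has no zeros away from the boundary. Other isomonodromic tau functions do have zeros: for quasi-permutation monodromy they contain a theta function of the covering curve as a factor \cite{K}. This is a source of effective divisors, provided one can show that the theta function is not identically zero on the covers in question.

Here we do this for the Galois closures of projections of nodal plane curves. The outcome is that for every $\e>0$ there is a $c>0$ such that the canonical class is big in the whole range
$$(1+\e)d\le g\le c\,d^2 .$$
This holds both on the normalized closure of $V_{d,g}$ and on its GIT quotient by $SL(3,\C)$, which is a projective moduli space of plane curves. Thus the question of Diaz and Harris has a positive answer for a positive proportion of all pairs $(d,g)$, and a very general curve in this range moves in no rational or elliptic family with only ordinary degenerations. We do not prove that the quotient is of general type. That would also require an analysis of its singularities.

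Our divisors are relatives of the syzygy divisors of Deopurkar and Patel \cite{DP}, whose connection with Galois closures comes from the work of Castryck, Vermeulen and Zhao \cite{CVZ}. The main term of their class is the signature of a family of Galois closures, a quantity exploited by Moishezon and Teicher \cite{MT}. For bigness of the canonical class on Hurwitz spaces with ordered branch points, see \cite{FM}. The difficulty in our case is that projections of plane curves are very special covers. We overcome it by twisting the theta function with divisors supported at a number of points that is small compared to $g$. Such a twist hardly changes the divisor class, but it makes non-vanishing provable by degeneration.

Section 2 introduces the theta functions and computes their classes (Theorem 1). In Section 3 we prove that they do not vanish on the Severi variety (Theorem 2), and deduce the bigness of the canonical class (Theorem 3).

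\section{Theta function of the Galois closure}

\subsection{Hurwitz spaces}

We work over $\C$, and all divisor classes have rational coefficients. A class is \emph{effective} if it contains an effective $\Q$-divisor. For a family $\pi:\cC\to S$ of nodal curves with relative dualizing class $\omega$ and Hodge class $\lambda$, we put $\pr{\alpha}{\beta}=\pi_*(\alpha\cdot\beta)$. The Grothendieck--Riemann--Roch theorem gives
\begin{equation}\label{grr}
c_1(R\pi_*F)=\lambda+\tfrac12\pr{F}{F-\omega},\qquad
12\lambda=\pr{\omega}{\omega}+[\text{nodes}]
\end{equation}
for a line bundle $F$, where a node $xy=t^j$ is counted $j$ times. We refer to \cite{ACGH} for these and other standard facts on curves and their moduli.

Put $n=2g+2d-2$. Let $\cH$ be the smooth stack of finite degree $d$ maps $f:C\to P$, where $C$ is a connected nodal curve of genus $g$, $P$ is a smooth rational curve, and the branch divisor has at least $n-1$ distinct points. A cover with $n$ distinct branch points is called \emph{simple}. The other covers form three divisors: $T$ (a point of ramification index 3), $D$ (two ramification points in one fiber) and $\delta$ (the curve $C$ has a node, possibly a separating one).

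Let $\cH^{\rm ord}$ be the normalized cover of $\cH$ on which the branch points $z_1,\dots,z_n$ are ordered. It is smooth. The points $z_i$ and $z_j$ collide along reduced divisors $T_{ij},D_{ij},\delta_{ij}$. With a transversal parameter $t$ and a coordinate $x$ on $P$, the local forms of the universal cover along these divisors are, respectively,
\begin{equation}\label{local}
y^3-3t^2y=x,\qquad \{u^2=x\}\sqcup\{v^2=x-t\},\qquad y^2=x^2-t^2 .
\end{equation}
The divisors $T,D,\delta$ pull back to $2\sum T_{ij}$, $\sum D_{ij}$, $2\sum\delta_{ij}$, the sums being taken over $i<j$.

On the universal target put $\sigma=-\frac12\omega_P$, so that $\pr{\sigma}{\sigma}=0$. Put $\zeta_i=z_i^*\sigma$. The class $\zeta=\sum\zeta_i$ is the pairing of $\sigma$ with the branch divisor, so it is defined on $\cH$. The section $z_i$ has class $\sigma+\zeta_i$, and (\ref{local}) gives $\zeta_i+\zeta_j=3T_{ij}+D_{ij}+\delta_{ij}$. Hence
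\begin{equation}\label{disc}
2(n-1)\zeta=3T+2D+\delta .
\end{equation}
In this notation the formula for the Hodge class \cite[Theorem 3]{KKZ}, restricted to collisions of two branch points, becomes
\begin{equation}\label{hodge}
24\lambda=T+3\delta-6\zeta
\end{equation}
(see also \cite[Section 2]{DP}).

\subsection{Definition of the theta function}

Let $f:C\to\PP^1$ be a simple cover. Its Galois closure $\varphi:X\to\PP^1$ is the smooth completion of the curve of orderings of the unramified fibers of $f$. It has degree $d!$ and comes with projections $\pi_1,\dots,\pi_d:X\to C$. Write $\varphi^*z_i=2R_i$. For a subset $I\subset\{1,\dots,n\}$ with $|I|\equiv n/2 \pmod 2$ we have the theta characteristic
$$\vartheta_I=\cO_X\Big(\sum_{i\in I}R_i\Big)\otimes\varphi^*\cO(\nu),\qquad |I|+2\nu=\frac n2-2 .$$
Given $2dk$ points $p_{jl},q_{jl}\in C$, not necessarily distinct, put
\begin{equation}\label{twist}
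\xi_j=\cO_C\Big(\sum_{l=1}^k(p_{jl}-q_{jl})\Big),\qquad
\Xi=\bigotimes_{j=1}^d\pi_j^*\xi_j .
\end{equation}
Then $\chi(\vartheta_I\otimes\Xi)=0$. In a family, the inverse determinant of the cohomology of $\vartheta_I\otimes\Xi$ therefore has a canonical section $\theta_I$, vanishing exactly where $H^0(X,\vartheta_I\otimes\Xi)\neq0$. We call $\theta_I$ the \emph{theta function}.

We say that $f$ is \emph{$(r,k)$-regular} if $\theta_I\ne0$ for some $I$ with $|I|\le r$ and some choice of the points in (\ref{twist}). This is an open condition on $f$. If it holds, then $\theta_I\neq 0$ for a general choice of the points.

\begin{remark}
The bundle $\varphi_*(\vartheta_I\otimes\Xi)$ extends a local system with quasi-permutation monodromy. The condition $\theta_I\ne0$ says that this bundle is a sum of copies of $\cO(-1)$, that is, that the corresponding Riemann--Hilbert problem is solvable. So $\theta_I=0$ is an equation of the Malgrange divisor; compare \cite{K}.
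\end{remark}

\subsection{The class of the theta function}

Let $\cH'$ be the stack of covers in $\cH^{\rm ord}$ together with $2dk$ smooth points $p_{jl},q_{jl}$ of $C$.

\begin{lemma}\label{class}
The theta function $\theta_I$ extends to a regular section of a line bundle on $\cH'$ of class
\begin{equation}\label{thetaclass}
\frac{d!}{24}\Big(10\lambda-2\delta+\zeta+\sum_{i\in I,\;j\notin I}(T_{ij}+3\delta_{ij})\Big)-\frac12\pr{\Xi}{\Xi}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi:\cX\to P$ be the normalization of the universal target over $\cH^{\rm ord}$ in the Galois closure. The maps $\pi_j$, and hence $\Xi$, extend to $\cX$. In the three cases (\ref{local}) the local equations of $\cX$ are
$$\begin{cases}y_1+y_2+y_3=0,\\ y_1y_2+y_1y_3+y_2y_3=-3t^2,\end{cases}\qquad u^2-v^2=t,\qquad x^2-y^2=t^2,$$
with $x=y_1y_2y_3$ in the first case. So the fibers are nodal, with $d!/6$, $d!/4$ and $d!/2$ nodes respectively, and the class of nodes is $d!\,(T/6+D/4+\delta/2)$. Next,
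$$\omega_\cX=\varphi^*\Big(\omega_P+\frac12\sum z_i\Big)=\varphi^*\Big(\Big(\frac n2-2\Big)\sigma+\frac\zeta2\Big),$$
so $\pr{\omega_\cX}{\omega_\cX}=d!\,(n/2-2)\zeta$. If $\lambda_\cX$ is the Hodge class of $\cX$, then (\ref{grr}), (\ref{disc}) and (\ref{hodge}) give
\begin{equation}\label{sign}
\frac18\pr{\omega_\cX}{\omega_\cX}-\lambda_\cX=\frac{d!}{288}(5T-9\delta-18\zeta)=\frac{d!}{24}(10\lambda-2\delta+\zeta).
\end{equation}

Blow up the $A_1$ singularities of $\cX$, which lie over the $T_{ij}$ and $\delta_{ij}$. The fibers remain nodal, and (\ref{sign}) is unchanged. Extend $\vartheta_I$ by the integral part of the $\Q$-divisor
$$\frac12\sum_{i\in I}\varphi^*z_i+\nu\,\varphi^*z_1 .$$
The divisors $\varphi^*z_i$ and $\varphi^*z_j$ contain the exceptional divisors over $T_{ij}$ with multiplicity 3, and those over $\delta_{ij}$ with multiplicity 1. Let $E$ be the sum of the exceptional divisors for which exactly one of $i,j$ lies in $I$. Then $\vartheta_I$ has class $\frac12\omega_\cX-\frac12E$, up to a class from the base. The latter does not affect the determinant of cohomology, since $\chi=0$. By (\ref{grr}), $\theta_I$ is a section of a line bundle of class
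$$\frac18\pr{\omega_\cX}{\omega_\cX}-\lambda_\cX-\frac12\pr{\Xi-\tfrac12E}{\Xi-\tfrac12E}.$$
The exceptional curves are disjoint $(-2)$-curves on which $\Xi$ is trivial. Hence $\pr{\Xi}{E}=0$ and
$$-\frac18\pr EE=\frac14\sum_{i\in I,\;j\notin I}\Big(\frac{d!}{6}T_{ij}+\frac{d!}{2}\delta_{ij}\Big),$$
which proves (\ref{thetaclass}).
\end{proof}

To remove the auxiliary points we average over them. The \emph{average} of a class on a finite flat cover is its push-forward divided by the degree of the cover. If a line bundle has a section that is non-zero on every component of the cover, then its average is effective, as one sees by taking the norm.

Let $\cC\to S$ be a non-isotrivial family of nodal curves of genus $g\ge3$ over a smooth variety, and let $C_s$ be a smooth fiber. Let $\hat\omega$ be the pullback to $\cC$ of the dualizing class of the stable model, and put $\kappa=\pr{\hat\omega}{\hat\omega}$. The classes $\lambda$ and $\kappa$ are effective, being pulled back from semiample classes on $\Mb_g$. The class $12\lambda-\kappa$ is effective by (\ref{grr}). For a rational $\tau>0$ put
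$$M=\frac{\hat\omega+\tau\kappa}{2g-2}.$$

\begin{lemma}\label{aver}
Fix countably many proper closed subsets of $C_s^N$. Outside a subset of codimension 2 in $S$ not containing $s$, there is a finite flat cover $S'\to S$ with sections $p_1,\dots,p_N$ of the smooth locus of $\cC\times_SS'\to S'$ such that:

{\rm(i)} over $s$, the tuple $(p_1,\dots,p_N)$ avoids the given subsets;

{\rm(ii)} the average of a pairing in which each $p_\alpha$ occurs at most once is obtained by replacing each $p_\alpha$ by $M$;

{\rm(iii)} the average of $\pr{p_\alpha}{p_\alpha}$ is $-\pr{M}{\hat\omega}$.
\end{lemma}

\begin{proof}
The dualizing class of $\Mb_{g,1}\to\Mb_g$ is nef and relatively ample, and $\kappa$ is ample on $\Mb_g$ \cite{CH}. So $M$ is the pullback of an ample class on $\Mb_{g,1}$. Take very general members $M_1,\dots,M_N$ of the resulting base point free system in a multiple of $M$. They are irreducible by Bertini's theorem. Outside codimension 2 in $S$ they are finite and flat over $S$, and they avoid the nodes and the components contracted in the stable model. Put $S'=M_1\times_S\dots\times_SM_N$. Then (i) holds because the $M_\alpha$ are very general, (ii) is the projection formula, and (iii) follows from adjunction.
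\end{proof}

\begin{theorem}\label{eff}
Let $S\to\cH$ be a family of covers over a smooth irreducible variety, with $g\geq 3$ and with non-isotrivial source curves. Assume that the general member is simple and $(r,k)$-regular, and that the monodromy is transitive on its branch points. Then the class
$$10\lambda-2\delta+\zeta+\frac{6r}{n}(4\lambda+\zeta)+\frac{288k}{g}\lambda$$
is effective on $S$.
\end{theorem}

\begin{proof}
We may discard subsets of codimension 2. Choose a component $S_1$ of the normalization of $S\times_\cH\cH^{\rm ord}$ and a set $I$ with $|I|\le r$, such that $\theta_I\ne0$ over a general point of $S_1$ for general auxiliary points. Apply Lemma \ref{aver} with $N=2dk$. By (i) we may assume that $\theta_I$ is non-zero on every component of $S_1\times_SS'$. Then the average of (\ref{thetaclass}) is effective.

The sum in (\ref{thetaclass}) is at most $\sum_{i\in I}\sum_{j\ne i}(T_{ij}+3\delta_{ij})$. By transitivity and (\ref{hodge}), the latter has average
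$$\frac{|I|}{n}(T+3\delta)=\frac{6|I|}{n}(4\lambda+\zeta).$$
For $j\ne j'$ the average of $\pr{\pi_j^*\xi_j}{\pi_{j'}^*\xi_{j'}}$ is zero by (ii). Further, $\pr{\pi_j^*\xi_j}{\pi_j^*\xi_j}=(d-1)!\,\pr{\xi_j}{\xi_j}$, and the average of $\pr{\xi_j}{\xi_j}$ is $-2k(\pr{M}{\hat\omega}+\pr MM)$. So the average of $-\frac12\pr\Xi\Xi$ is
$$d!\,k\,\Big(\frac{2g-1}{(2g-2)^2}+\frac{g\tau}{g-1}\Big)\kappa .$$
For small $\tau$ the number in parentheses is less than $1/g$. It remains to multiply by $24/d!$ and to use that $\lambda$, $12\lambda-\kappa$ and $T+3\delta$ are effective.
\end{proof}

\section{Canonical class of the Severi variety}

\subsection{The space of plane curves}

From now on $d$ is large and $g\ge d$. Let $\widetilde V_{d,g}$ be the normalization of the closure of $V_{d,g}$ in the projective space of curves of degree $d$. By \cite{DH1,DH2}, it contains a smooth open subset $W$, with complement of codimension at least 2, that parametrizes maps $C\to\PP^2$ of the following two kinds:
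\begin{itemize}
\item $C$ is smooth, and is the normalization of a curve whose singularities are nodes and at most one cusp, tacnode or ordinary triple point;
\item $C$ has one node, and is a partial normalization of a nodal curve.
\end{itemize}
The maps of the second kind form a divisor $\Delta$. The universal curve over $W$ has smooth total space. Let $L$ be the pullback to it of the class of a line, and put
$$A=\pr LL,\qquad B=\pr L\omega .$$
Then $A$ is the hyperplane class, and the canonical class of $W$ is \cite{DH1}
\begin{equation}\label{K}
K=11\lambda-2\Delta+\tfrac32(B-A).
\end{equation}
(Indeed, $W$ is an unobstructed open substack of the stack of stable maps. So $K$ is $13\lambda-2\Delta$ minus the first Chern class of the derived direct image of $T_{\PP^2}$, which is $2\lambda+\frac32(A-B)$ by (\ref{grr}).)

The normal sheaf of a map in $W$ is $\omega_C\otimes L^3$, except that a cusp lowers the degree of its torsion free quotient by one. Consequently the general member of $W$ has only ordinary flexes and bitangents. It also follows that $PGL(3,\C)$ acts freely on $W$ outside codimension 2. To see this, note first that all curves in $W$ are GIT stable, since their multiplicities are at most 3. Let $\gamma\ne1$ fix a point of $W$; it has finite order. Choose ten general points $x_i$ on a component of degree at least $d/2$. Sections of the normal sheaf take arbitrary values at the twenty points $x_i,\gamma x_i$. Thus the fixed locus of $\gamma$ has codimension at least 10, and its translates sweep out a set of codimension at least 2.

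Consider the normal projective variety
$$Y_{d,g}=\widetilde V_{d,g}/\!/SL(3,\C),$$
and let $Y^\circ\subset Y_{d,g}$ be the quotient of the free locus of $W$. It is smooth. Its complement has codimension at least 2, because the preimage of any divisor of $Y_{d,g}$ contains a divisor. The classes $\lambda,\Delta,A,B$ descend uniquely to $Y^\circ$, the canonical class of $Y^\circ$ is again given by (\ref{K}), and $A$ extends to an ample class on $Y_{d,g}$. The product $W\times\PP^2$ descends to a bundle of planes $\cP\to Y^\circ$. We put $h=-\frac13K_{\cP/Y^\circ}$, which restricts to the class of a line on each fiber.

A point of $\cP$ is a plane curve together with a center of projection $O$. We resolve the projection by blowing up the universal curve along the preimage of $O$. When $O$ is a smooth point of the curve, this attaches to $C$ a rational component of degree one.

\begin{lemma}\label{proj}
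Projection defines a morphism $S\to\cH$, where $S\subset\cP$ is open with complement of codimension at least 2. The monodromy is transitive on the branch points, and on $S$
\begin{equation}\label{pull}
\delta=\Delta+A+dh,\qquad \zeta=A+B+(g+d-1)h .
\end{equation}
\end{lemma}

\begin{proof}
The projection of any member of $W$ from a general point lies in $\cH$. For a general member of $W$ the projection is simple unless $O$ lies on the curve, on a flex tangent or on a bitangent, and for all but finitely many such $O$ exactly two branch points collide. This proves the first claim. The second holds because the variety of triples (curve, point on it, point on the tangent line) is irreducible.

It suffices to check (\ref{pull}) on the two factors of $W\times\PP^2$. The divisor of pairs with $O$ on the curve has class $A+dh$, which gives $\delta$. For fixed $O$, let $E$ be the exceptional divisor of the blow-up. Then $\sigma$ pulls back to $L-E$, and $\zeta=\pr{\omega+E}{L-E}=B+A$. For a fixed curve, the branch divisor is cut out by the dual curve, of degree $n$, on the line dual to $O$. The class of a line in the dual plane is $\sigma+h/2$, so $\zeta=nh/2$.
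\end{proof}

\subsection{Non-vanishing of the theta function near the boundary}

The following statement is the heart of the argument.

\begin{theorem}\label{reg}
For every $\eta>0$ there is a $c>0$ with the following property. If $d\le g\le c\,d^2$, then the projection of a general curve in $V_{d,g}$ from a general point is $(r,k)$-regular for some $r,k\le\eta g$.
\end{theorem}

Note that the hypothesis forces $d\ge1/c$, so $d$ is automatically large. We will degenerate the projection into many covers of bounded degree. Three lemmas are needed. The first one provides the basic regular cover.

\begin{lemma}\label{FM}
Let $C$ be a smooth curve of genus $\gamma\ge1$ such that $h^0(F)\le k$ for all line bundles $F$ of degree $\gamma-1$. Let $f:C\to\PP^1$ be a simple cover of degree $\gamma+1$ with $h^0(f^*\cO(1))=2$. Then $f$ is $(0,k)$-regular.
\end{lemma}

\begin{proof}
Here $n=4\gamma$ and $\vartheta_\emptyset=\varphi^*\cO(\gamma-1)$. Let $F$ have degree $\gamma-1$. Subtracting $k$ general points makes $h^0=0$ and $h^1=k$, and then adding $k$ general points makes $h^1=0$. Hence the divisors
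$$\{F:\ h^0(F\otimes\xi_j)>0\}\subset{\rm Pic}^{\gamma-1}(C),$$
with $\xi_j$ as in (\ref{twist}), move in a family without base points. For general $\xi_1,\dots,\xi_{\gamma+1}$ these $\gamma+1$ divisors have empty intersection.

Let $a:C^{\gamma+1}\to J={\rm Pic}^{\gamma+1}(C)$ be the summation map. Fix $F$ of degree $\gamma-1$, and consider the complex
$$\mathcal F=Ra_*\big((F\otimes\xi_1)\boxtimes\dots\boxtimes(F\otimes\xi_{\gamma+1})\big).$$
Any $Q\in{\rm Pic}^0(J)$ pulls back to $\alpha\boxtimes\dots\boxtimes\alpha$ for some $\alpha\in{\rm Pic}^0(C)$. By the K\"unneth formula,
$$R\Gamma(J,\mathcal F\otimes Q)=\bigotimes_{j=1}^{\gamma+1}R\Gamma(C,F\otimes\alpha\otimes\xi_j)=0,$$
since at least one factor vanishes. So the Fourier--Mukai transform of $\mathcal F$ is zero. This transform is an equivalence \cite{Mu}, and therefore $\mathcal F=0$.

Near the non-special point $f^*\cO(1)\in J$, the map $a$ is the finite flat map to the symmetric power of $C$ followed by a $\PP^1$-bundle. So it is flat there. Its fiber over this point is $X$, because the pencil meets the diagonal of the symmetric power transversally. The divisors containing a given point of $C$ form one point of the pencil, so $F\boxtimes\dots\boxtimes F$ restricts to $\varphi^*\cO(\gamma-1)$ on $X$. Base change now gives $R\Gamma(X,\vartheta_\emptyset\otimes\Xi)=0$.
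\end{proof}

The second lemma says that regularity is additive near the boundary of the space of admissible covers.

\begin{lemma}\label{glue}
Consider a family of connected admissible covers over a disc, simple for $t\ne0$. Suppose that for $t=0$ the target is a tree of rational curves $P_a$, not necessarily stable, and the cover is unramified over its nodes. Suppose that the preimage of each $P_a$ consists of copies of $P_a$ and at most one further connected curve $C_a$, which is an $(r_a,k_a)$-regular simple cover of $P_a$. Then for small $t\ne0$ the cover is $(\sum r_a,\sum k_a)$-regular.
\end{lemma}

\begin{proof}
For each $C_a$ choose a set $I_a$ of branch points as in the definition of regularity, and let $\nu_a$ be the corresponding integer. For each $j=1,\dots,d$ choose $2k_a$ general points on $C_a$. Extending all these points to sections gives line bundles $\xi_1,\dots,\xi_d$ of the form (\ref{twist}) on the family, with $k=\sum k_a$. Put $I=\bigcup I_a$. Choose also a line bundle $G$ on the family of targets that has degree $\nu_a+1$ on $P_a$ if $C_a$ is present, and degree $0$ otherwise.

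The Galois closures extend to a finite flat cover $\varphi$ of the family of targets, \'etale over the nodes. Consider the vector bundle
$$\mathcal E=\varphi_*\Big(\cO\Big(\sum_{i\in I}R_i\Big)\otimes\Xi\Big)\otimes G .$$
If $C_a$ is absent, $\mathcal E|_{P_a}$ is trivial. Otherwise $\varphi^{-1}(P_a)$ is a disjoint union of copies of the Galois closure of $C_a$. On each copy, $\deg(C_a/P_a)$ of the maps $\pi_j$ are the projections to $C_a$. The others map to copies of $P_a$, on which the $\xi_j$ are trivial. By regularity and the generality of the points, $\mathcal E|_{P_a}(-1)$ has no cohomology, so again $\mathcal E|_{P_a}$ is trivial.

Since the central target is a tree, $\mathcal E$ is trivial on it. Twisting by minus a section through a smooth point gives a bundle without cohomology for $t=0$, and hence for small $t$. For $t\ne0$ this bundle is a twist of $\varphi_*(\vartheta_I\otimes\Xi)$ with $\chi=0$, so it is $\varphi_*(\vartheta_I\otimes\Xi)$ itself.
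\end{proof}

A double cover with two branch points is $(1,0)$-regular, since in this case $X=\PP^1$ and $\vartheta_{\{1\}}=\cO(-1)$. Combining this with Lemma \ref{FM} produces regular plane curves.

\begin{lemma}\label{cell}
For $\gamma\geq 3$, the projection of a general curve in $V_{\gamma+2,\gamma}$ from a general point is $(1,\lfloor\sqrt\gamma\rfloor)$-regular.
\end{lemma}

\begin{proof}
The curve is the image of a general curve $C$ of genus $\gamma$ under a general line bundle $L$ of degree $\gamma+2$. By the Brill--Noether theorem, $h^0(F)^2\le\gamma$ whenever $\deg F=\gamma-1$. For general $p\in C$ the pencil $|L-p|$ therefore satisfies the hypotheses of Lemma \ref{FM} with $k=\lfloor\sqrt\gamma\rfloor$.

Let the center of projection tend to $p$. The limit cover lies in $\delta$: it is the cover given by $|L-p|$ with one more sheet attached at $p$. Blowing up $x=t=0$ in the last model of (\ref{local}) replaces the node by a double cover with two branch points over a new component of the target. Now apply Lemma \ref{glue}.
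\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Regularity is an open condition and $V_{d,g}$ is irreducible, so one example suffices. We obtain it by inserting the curves of Lemma \ref{cell} at the multiple points of a line arrangement, in the spirit of patchworking \cite{Sh}. Fix $\gamma\ge4$ with $\gamma^{-1/2}\le\eta$, and put $m=\gamma+2$.

\smallskip
\emph{Step 1: asymptotes.} A general affine curve in $V_{m,\gamma}$ has $m$ asymptotes. The map sending the curve to its asymptotes is dominant, because its normal bundle twisted by $L^{-2}$ is $\omega_C\otimes L$, which has no $H^1$. So for $m$ general lines and a general direction of projection, there is a curve in $V_{m,\gamma}$ with these asymptotes whose projection is $(1,\lfloor\sqrt\gamma\rfloor)$-regular. Rational directions are Zariski dense. We can therefore fix $m$ distinct rational directions such that the same is true for general lines with these directions and a general direction of projection. After a rational linear change of coordinates, the first two of them are horizontal and vertical.

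\smallskip
\emph{Step 2: the arrangement.} Write
$$g+d-1=(2m-3)N+e,\qquad m\le e<3m .$$
Since $d\le g$, we have $N\le g/\gamma$. Enumerate the integer points of the positive quadrant so that the first $j$ of them lie in a square of side $\lceil\sqrt j\rceil$, and each point after the first shares a horizontal or vertical line with an earlier one.

For $1\le j\le N$, draw the lines with our $m$ directions through the first $j$ points. Then repeat the following $N-j$ times: take a general point on a line already drawn, and draw the other $m-1$ lines through it. This gives $N$ \emph{marked} points of multiplicity $m$. Let $l_j$ be the total number of lines. Then
$$l_1=N(m-1)+1,\qquad 0\le l_j-l_{j+1}\le m-1,\qquad l_N\le C_0\sqrt N,$$
where $C_0$ depends only on the chosen directions. For large $d$ we have $l_1\ge d$, because $g\geq d$ and $(m-1)/(2m-3)>1/2$. For small $c$ we have $l_N<d$. So there is a $j$ with $d-m\le l_j<d$.

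Add $d-l_j$ general lines. Mark $e$ of the double points where they meet the old lines, at least one on each new line. We now have $d$ lines $\ell_1,\dots,\ell_d$, and any two of them are joined by a chain of lines meeting at marked points.

\smallskip
\emph{Step 3: deformation.} Choose a general center $O\in\PP^2$. Pass to an affine chart, with coordinate $z\in\C^2$, that has $O$ at infinity and contains all multiple points $o_a$ of the arrangement. Let $m_a$ be the multiplicity of $o_a$, and write $i\in a$ if $\ell_i(o_a)=0$. Choose general constants $\beta_1,\dots,\beta_d$. For a polynomial $q_a$ of degree at most $m_a-2$, consider the curve
$$E_a:\qquad G_a(w)=\prod_{i\in a}\big(\ell_i(o_a+w)+\beta_i\big)+q_a(w)=0 .$$
These are exactly the curves of degree $m_a$ whose asymptotes are the factors of the product. Choose initial values $q_a^0$ as follows.
\begin{itemize}
\item At the $N$ marked points of multiplicity $m$, let $E_a\in V_{m,\gamma}$ have a $(1,\lfloor\sqrt\gamma\rfloor)$-regular projection in the direction of $O$. This is possible by Step 1.
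\item At the $e$ marked double points, take $q_a^0=1$. Then $E_a$ is a smooth conic, and its projection is $(1,0)$-regular.
\item At the unmarked points, take $q_a^0=0$. Then $E_a$ is a nodal union of lines.
\end{itemize}
Put $\ell_{i,t}=\ell_i+t\beta_i$ and
$$F(z;t,q)=\prod_{i=1}^d\ell_{i,t}(z)+\sum_a t^{m_a}q_a\Big(\frac{z-o_a}{t}\Big)\prod_{i\notin a}\ell_{i,t}(z).$$
The factor $t^{m_a}q_a((z-o_a)/t)$ is a polynomial divisible by $t^2$. For $b\ne a$, the product over $i\notin b$ contains at least $m_a-1$ of the lines through $o_a$. Hence $t^{-m_a}F(o_a+tw;t,q)$ is a polynomial, and
\begin{equation}\label{lim}
t^{-m_a}F(o_a+tw;t,q)\big|_{t=0}=c_aG_a(w),\qquad c_a=\prod_{i\notin a}\ell_i(o_a)\ne0 .
\end{equation}

Near each node of the initial curve $E_a$ this polynomial has a unique critical point in $w$. The critical value is a holomorphic function of $(t,q)$ near $(0,q^0)$. By (\ref{lim}), its differential in $q$ at $(0,q^0)$ is $c_a$ times the evaluation of $q_a$ at the node. The nodes of a reduced nodal curve of degree $m_a$ impose independent conditions on polynomials of degree at most $m_a-2$, since $H^1(\omega\otimes L)=0$ on the normalization. So the implicit function theorem gives $q(t)$, with $q(0)=q^0$, for which all these critical values vanish. Let $\Gamma_t$ be the curve $F(z;t,q(t))=0$.

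\smallskip
\emph{Step 4: the limit cover.} Blow up the points $(o_a,0)$ in the product of $\PP^2$ with the disc. By (\ref{lim}), the limit of $\Gamma_t$ consists of the $d$ lines, now disjoint, and the curves $E_a$ in the exceptional planes. It crosses the double curves of the central fiber transversally. So for small $t\ne0$ the only singularities of $\Gamma_t$ are the nodes coming from the nodes of the $E_a$. Normalize the family along these nodes. The central fiber remains connected by Step 2, so $\Gamma_t$ is irreducible.

The points $o_a$ have distinct images $x_a$ under the projection from $O$. Blow up the points $(x_a,0)$ in the family of targets, and the points above them on the lines $\ell_i$ with $i\notin a$. The projection becomes a family of admissible covers. Over the original component of the target the central cover is trivial. Over the component attached at $x_a$ it consists of the normalization of $E_a$ and trivial sheets, and it is unramified over the node.

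The number of branch points is $(4m-6)N+2e=2g+2d-2$, so $\Gamma_t\in V_{d,g}$. By Lemma \ref{glue} its projection is $(r,k)$-regular with
$$r=N+e\le\frac g\gamma+3m,\qquad k=N\lfloor\sqrt\gamma\rfloor\le\frac g{\sqrt\gamma}.$$
Both numbers are at most $\eta g$ when $d$ is large.
\end{proof}

\subsection{Inequalities between the divisors}

We can now prove the main result.

\begin{theorem}\label{main}
For every $\e>0$ there is a $c>0$ with the following property. If $(1+\e)d\le g\le c\,d^2$, then on $Y_{d,g}$ the class $K-\alpha A$ is effective for every rational number
$$\alpha<\frac{g-d-1}{36\,d}.$$
In particular, the canonical classes of $Y_{d,g}$ and of $\widetilde V_{d,g}$ are big.
\end{theorem}

For classes on $Y^\circ$ we write $Z\ge Z'$ if $Z-Z'+\rho A$ is effective for all rational $\rho>0$. Since $A$ is ample on $Y_{d,g}$, this relation is preserved under limits in any finite-dimensional space of classes. Put
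$$\mu=\frac{g-1}{d},\qquad H=\frac B\mu-A .$$
The next lemma is a form of the positivity of the N\'eron--Tate height.

\begin{lemma}\label{height}
We have $H\ge0$ and $12\lambda+H\ge\Delta$.
\end{lemma}

\begin{proof}
Let $F$ be a line bundle of degree zero on the general fiber of the universal curve over $Y^\circ$. By Lemma \ref{aver}, on a finite cover there are sections $p_0,\dots,p_g$ such that, for every $j$, the bundle $F^{j}(p_1+\dots+p_g-p_0)$ has no cohomology over the general point of each component. The average of its inverse determinant of cohomology is then effective. By (\ref{grr}) it has the form $-\frac12j^2\pr FF+jZ_1+Z_2$, with $Z_1,Z_2$ independent of $j$. Letting $j\to\infty$ gives $-\pr FF\ge0$.

Let $\Delta'\subset\Delta$ be the divisor where $C$ is reducible with a rational component, and let $E$ be the divisor swept out by these components. Then $\hat\omega=\omega-E$, and
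$$\pr EE=-\Delta',\qquad\pr{E}{\hat\omega}=0,\qquad\pr LE\ge\Delta',\qquad\kappa=12\lambda-\Delta+\Delta' .$$
Taking for $F$ a multiple of $L+E-\hat\omega/(2\mu)$, we obtain
$$H\ge\Big(2+\frac1\mu\Big)\pr LE-\Delta'+\frac{\kappa}{4\mu^2}\ge\Delta' .$$
Both claims follow, because $\kappa\ge0$.
\end{proof}

We also need to eliminate the center of projection.

\begin{lemma}\label{center}
Let $Z$ be a class on $Y^\circ$ such that $Z+bh$ is effective on $\cP$. Then
$$Z+\frac{b}{2g-2}\,B\ge0 .$$
\end{lemma}

\begin{proof}
After passing to a multiple, $b$ is a non-negative integer and we have a family of ternary forms of degree $b$, generically non-zero. By Lemma \ref{aver}, on a finite cover there are three sections $p_1,p_2,p_3$ of the universal curve that are generically not collinear. In the basis given by three general points of a general curve, some coefficient of the form is non-zero, say that of multidegree $(b_1,b_2,b_3)$. By Lemma \ref{aver}(i) we may assume that this coefficient is non-zero on every component of the cover. It is a section of a line bundle of class $Z+\sum b_i\pr{p_i}{L}$. The average of this class is
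$$Z+b\pr ML=Z+\frac{b}{2g-2}\big(B-\pr LE+\tau d\kappa\big),$$
with $E$ as in the previous proof. Now let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For large $d$ we have $\mu\ge1+\e/2$. Fix a rational $\eta\in(0,\frac12)$ with $78\eta\le\frac34\cdot\frac{\e}{2+\e}$, so that $78\eta\le\frac34(1-1/\mu)$. Apply Theorem \ref{reg} with $\eta/300$ in place of $\eta$, and then apply Theorem \ref{eff} to the family of Lemma \ref{proj}. The class $\lambda$ is effective, and so is $\zeta$ by (\ref{disc}). Since $n\ge2g$, we find that $(10+\eta)\lambda-2\delta+(1+\eta)\zeta$ is effective on $\cP$. By (\ref{pull}) this class equals
\begin{equation}\label{slope}
(10+\eta)\lambda-2\Delta+B-A+\eta(A+B)+\big(g-1-d+\eta(g-1+d)\big)h .
\end{equation}
By Lemma \ref{height} we have $B\ge\mu A\ge A$. So Lemma \ref{center} gives
$$(10+\eta)\lambda-2\Delta-A+\Big(\frac32-\frac1{2\mu}\Big)B+3\eta B\ge0 .$$
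In view of (\ref{K}), this reads
\begin{equation}\label{one}
K\ge(1-\eta)\lambda+\tfrac12H-3\eta B .
\end{equation}
On the other hand, (\ref{K}) and Lemma \ref{height} give
\begin{equation}\label{two}
K\ge-13\lambda-2H+\frac32\Big(1-\frac1\mu\Big)B .
\end{equation}
Add (\ref{two}) to 26 times (\ref{one}). The coefficients of $\lambda$ and $H$ become positive, and therefore
$$27K\ge\Big(\frac32\Big(1-\frac1\mu\Big)-78\eta\Big)B\ge\frac34\Big(1-\frac1\mu\Big)B\ge\frac34(\mu-1)A .$$
This is the assertion for $Y_{d,g}$. Pulling back to $W$ gives the assertion for $\widetilde V_{d,g}$.
\end{proof}

\begin{corollary}
Let $d$ and $g$ be as in Theorem \ref{main}. Suppose that a family of complete curves in $W$, of geometric genus $b$ and degree $a$, sweeps out a dense subset of $W$. Then
$$2b-2\ge\frac{g-d-1}{36\,d}\,a .$$
In particular, no complete rational or elliptic curve in $W$ passes through a very general point.
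\end{corollary}

\begin{proof}
Let $\Gamma$ be the normalization of a very general member of the family. Its normal sheaf in the smooth variety $W$ is generically generated by sections, so $K\cdot\Gamma\le2b-2$. Theorem \ref{main} bounds $K\cdot\Gamma$ from below.
\end{proof}

We close with some comments on the range and the scope of Theorem \ref{main}.

For $g\le d-3$ the three coordinate sections can move in a Grassmannian of positive dimension, so $Y_{d,g}$ is uniruled. The lower bound on $g$ in the theorem comes arbitrarily close to this range, in relative terms.

At the other end, $Y_{d,g}$ is unirational once $g$ exceeds roughly $d^2/3$. For smooth curves, $\widetilde V_{d,g}$ is a projective space, and the conclusions of Theorems \ref{reg} and \ref{main} are false. So the upper bound has the right order of magnitude, although our constant $c$ is very small.

Restricting (\ref{slope}) to a fixed general center shows that
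$$\Delta\le(5+\eta)\lambda+(\tfrac12+\eta)B$$
on every complete curve in $W$ through a general point. By comparison, a pencil of smooth plane curves of large degree has $\Delta/\lambda\to6$ and $B/\lambda\to0$. The canonical class (\ref{K}) corresponds to the ratio $11/2$, which lies between these two values.

Finally, Theorem \ref{main} produces pluricanonical forms on the smooth locus of $Y_{d,g}$, and we have not shown that they extend to a resolution. On $\widetilde V_{d,g}$ they certainly do not, since that variety is uniruled by orbit closures. On $Y_{d,g}$ the question involves the singularities along the loci of curves with multiple components or with points of high multiplicity, which are not studied here.

\end{document}
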